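\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sinc}{sinc}
\renewcommand{\Im}{\operatorname{Im}}

\title{Universality and ordering for conditional measures of log-gases in an inhomogeneous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the log-gas on the real line at inverse temperature $0<\beta\le 2$, with a reference measure that is only required to satisfy polynomial upper and lower bounds. The measure may be discrete or singular, and no translation symmetry is assumed. Freeze a configuration of density $\rho$ outside $[-R,R]$. We prove that, for all but countably many densities below a threshold set by the medium, the law of the particles inside converges as $R\to\infty$ to a limit that depends on the frozen configuration only through $\rho$. We also prove that the pure Gibbs states are totally ordered by inclusion, with finitely many of each density. This is an analogue, for every $\beta\le2$, of the ordering theorem of de Branges. Exceptional densities can occur, but not in a periodic medium.
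\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

This paper is about the way in which a one-dimensional log-gas forgets its boundary condition. The main results are Theorems \ref{thm:univ} and \ref{thm:order}.

The model case is the sine process. By a theorem of Ghosh \cite{Gh}, its points outside $[-R,R]$ determine how many points lie inside. Bufetov \cite{Buf} found the conditional law of these points: for almost every configuration $X$ it is proportional to
\begin{equation}\label{eq:intro}
\prod_{i<j}|t_i-t_j|^\beta\,\prod_i\ \prod_{p\in X,\,|p|>R}\Big|1-\frac{t_i}{p}\Big|^\beta d\mu(t_i),\qquad t_i\in[-R,R],
\end{equation}
with $\beta=2$ and $\mu$ the Lebesgue measure. He asked whether the sine process is recovered as $R\to\infty$. Kuijlaars and Mi\~na-D\'iaz \cite{KM} showed that it is, for every deterministic $X$ of density one for which the product converges. Molag and Stevens \cite{MS} treated the Bessel process. Both papers use orthogonal polynomials and Riemann--Hilbert analysis.

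For general $\beta$, Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM} proved that \eqref{eq:intro} gives the conditional laws of $\mathrm{Sine}_\beta$. Assiotis \cite{As} showed that $\mathrm{Sine}_\beta$ is the only stationary process of finite energy with this property; see also \cite{CL}, the tail triviality in \cite{AS}, and the characterization by loop equations in \cite{BH}. These results concern Lebesgue measure.

Bufetov's description, however, applies to a large class of determinantal processes without translation symmetry. It is therefore natural to regard $\mu$ in \eqref{eq:intro} as an arbitrary \emph{medium}, for example a lattice, a periodic or random potential, or a singular measure.

\begin{problem}\label{prob}
For a general medium $\mu$, do the measures \eqref{eq:intro} converge to a limit that depends on $X$ only through its density? Which point processes have the conditional laws \eqref{eq:intro}?
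\end{problem}

There is now no explicit candidate for the limit, and one can neither integrate by parts nor average over translations. For $\beta=2$, spectral theory suggests an answer. The relevant processes come from Hilbert spaces of entire functions inside $L^2(\mu)$, see \cite{BS}. The ordering theorem of de Branges \cite{dB} arranges such spaces in chains; see \cite{ELW} for measures of polynomial growth. Nested spaces in turn give nested determinantal processes \cite{Ly}. We show that this picture holds for every $\beta\le2$, although the Hilbert spaces are no longer there.

\subsection{Notation and statement of main results}

Throughout, $0<\beta\le2$, and $\mu$ is a Borel measure on $\R$ with the following properties.

\begin{assumption}\label{ass}
\begin{enumerate}
\item[(a)] For some $\kappa\ge2$, the function $\varphi(t)=(1+|t|)^{-\kappa}$ is $\mu$-integrable.
\item[(b)] For some $\sigma>0$ there are constants $c,L>0$ and Borel sets $I_n\subset[n/\sigma-L,n/\sigma+L]$, $n\in\Z$, at mutual distance at least $c$, such that $\mu(I_n)\ge c(1+|n|)^{-L}$.
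\end{enumerate}
\end{assumption}

Let $\rho_*\in(0,\infty]$ be the supremum of the numbers $\sigma$ allowed in (b). For the counting measure on $\Z$ we have $\rho_*=1$, the density of full packing. If $\mu$ has a density $v$ such that $v$ and $1/v$ grow at most polynomially, then $\rho_*=\infty$.

A configuration is a locally finite set $X\subset\R$, and $X(B)=\#(X\cap B)$. Following \cite{KM}, we call $X$ \emph{admissible with density $\rho$} if
\[
\lim_{r\to\infty}\frac{X([0,r])}{r}=\lim_{r\to\infty}\frac{X([-r,0])}{r}=\rho
\quad\text{and}\quad
\lim_{r\to\infty}\sum_{p\in X,\ 0<|p|\le r}\frac1p\ \text{ exists}.
\]
Infinite sums and products over $X$ are taken in principal value. We put
\[
N(R)=X([-R,R]),\qquad E_R^X(t)=\prod_{p\in X,\ |p|>R}\Big(1-\frac tp\Big).
\]

For a weight $w\ge0$, let $\PP(w,N)$ be the law of the set $\{t_1,\dots,t_N\}$ under
\[
\frac1Z\prod_{i<j}|t_i-t_j|^\beta\prod_i w(t_i)\,d\mu(t_i).
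\]
We say that it is \emph{defined} if $w\mu$ has at least $N$ points of support and integrates $(1+|t|)^{\beta(N-1)}$. The conditional measure \eqref{eq:intro} is
\[
\PP_R^X=\PP\big(|E_R^X|^\beta\chi_{[-R,R]},\,N(R)\big).
\]

Let $\mathcal T_R$ be the $\sigma$-field generated by $X\setminus[-R,R]$ and $N(R)$. A \emph{Gibbs state} is a probability measure on admissible configurations with density in $(0,\rho_*)$ under which, for every $R$, the conditional law of $X\cap[-R,R]$ given $\mathcal T_R$ is $\PP_R^X$. It is \emph{pure} if $\mathcal T=\bigcap_R\mathcal T_R$ is trivial, and then its density is not random. Every Gibbs state is a mixture of pure ones by the standard decomposition \cite[Chapter 7]{Geo}.

We write $\PP\preceq\PP'$ if the two point processes can be coupled so that $X\subset X'$.

\begin{theorem}\label{thm:univ}
There are Gibbs states $\QQ_\rho$ of density $\rho$, for $0<\rho<\rho_*$, and an at most countable set $\mathcal E$, depending only on $\mu$ and $\beta$, with the following property. If $\rho\in(0,\rho_*)\setminus\mathcal E$ and $X$ is any admissible configuration with density $\rho$, then
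\[
\lim_{R\to\infty}\PP_R^X=\QQ_\rho
\]
in total variation on every bounded set. In particular, $\QQ_\rho$ is then the only Gibbs state of density $\rho$.
\end{theorem}

The second theorem covers the exceptional densities as well.

\begin{theorem}\label{thm:order}
Any two pure Gibbs states $\PP,\PP'$ satisfy $\PP\preceq\PP'$ or $\PP'\preceq\PP$. For every $\rho\in(0,\rho_*)$ there are only finitely many pure Gibbs states of density $\rho$, and $\QQ_\rho$ is the smallest of them.
\end{theorem}

The proof shows that two pure states of equal density differ by finitely many particles. So the only possible phase transition is the trapping of finitely many extra particles. This does happen in some media, see Appendix \ref{app}. It is ruled out by translation symmetry.

\begin{theorem}\label{thm:stat}
If $\mu$ is periodic, then $\mathcal E=\emptyset$. More generally, let $\mu$ be random, with a law that is invariant under integer translations, and suppose that almost surely Assumption \ref{ass} holds with $\rho_*\ge\rho_0$. Then for each $\rho\in(0,\rho_0)$ we have $\rho\notin\mathcal E$ almost surely.
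\end{theorem}

For Lebesgue measure, $\QQ_1=\mathrm{Sine}_\beta$ by \cite{DHLM}. Thus the conditional measures converge to $\mathrm{Sine}_\beta$, for all $\beta\le2$, under exactly the hypotheses of \cite{KM}. The same theorems give a unique Gibbs state at every density in $(0,1)$ for the log-gas on $\Z$.

We prove nothing for $\beta>2$, where the basic inequality of the paper fails (Appendix \ref{app}). We also do not know whether $\mathcal E$ can be non-empty for $\beta<2$ when $\mu$ has a density bounded above and below.

\subsection{Outline of the proof}

The proof in \cite{KM} places the weight between two simpler weights and applies the comparison method of Lubinsky \cite{Lub}. That method rests on the extremal property of Christoffel functions, which is special to $\beta=2$. We keep the two-sided comparison and replace the extremal property by a correlation inequality.

A \emph{finite log-gas} with distinct real nodes $x_j$ and weights $z_j>0$ is the law on $N$-element sets $S$ of indices given by
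\begin{equation}\label{eq:finite}
\pi(S)\propto\Delta(S)^\beta\prod_{j\in S}z_j,\qquad \Delta(S)=\prod_{i,j\in S,\ i<j}|x_i-x_j|.
\end{equation}
Let $\eta_j$ be the indicator of the event $j\in S$.

\begin{proposition}\label{prop:neg}
In a finite log-gas with $\beta\le2$ we have $\Cov(\eta_i,\eta_j)\le0$ for $i\ne j$.
\end{proposition}

For $\beta=2$ this is a standard property of determinantal measures. For $\beta\le2$ the generating polynomial of \eqref{eq:finite} is known to be Lorentzian, see Zhang \cite{Zh}, but that property does not imply negative correlation. We prove Proposition \ref{prop:neg} in Section \ref{sec:neg}, by a maximum principle in the positions of the nodes and an induction on their number. An induction on the number of sites is also used in \cite{Ind}, to locate the zeros of generating functions of interval counts for all $\beta$.

For a compact interval $K$ put
\[
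\delta_K(\PP,\PP')=\sup_A\big(\PP(A)-\PP'(A)\big),
\]
where $A$ runs over the events that depend only on $X\cap K$ and are increasing for inclusion. This quantity is convex in each argument, satisfies the triangle inequality, and is at most the total variation distance. By Strassen's theorem \cite{St} and compactness, $\PP\preceq\PP'$ if and only if $\delta_K(\PP,\PP')=0$ for all $K$. The next result is our substitute for Lubinsky's inequality.

\begin{proposition}\label{prop:comp}
Let $\PP_i=\PP(w_i,N_i)$ be defined for $i=1,2$. Let $q\not\equiv0$ be a polynomial with only real zeros and $\deg q\le N_2-N_1$. Suppose that
\[
w_2|q|^\beta\le w_1\ \text{ on }\R,\qquad w_1\le(1+\varepsilon)\,w_2|q|^\beta\ \text{ on }K.
\]
Then $\delta_K(\PP_1,\PP_2)\le e^{\varepsilon M}-1$, where $M$ is the mean of $X(K)$ under $\PP_2$.
\end{proposition}

We prove this in Section \ref{sec:comp}. In Section \ref{sec:sand} we construct $\QQ_\rho$ as an increasing limit and obtain the following bounds.

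\begin{proposition}\label{prop:sand}
There are point processes $\QQ_\rho$, $0<\rho<\rho_*$, with the following properties.
\begin{enumerate}
\item[(a)] $\QQ_\rho$ is a Gibbs state of density $\rho$, and $X(K)$ has finite mean for every $K$.
\item[(b)] Let $X$ be admissible with density $\rho$, and let $\rho<\rho'<\rho_*$. Then $\PP_R^X$ is defined for large $R$, and for every $K$,
\[
\lim_{R\to\infty}\delta_K(\QQ_\rho,\PP_R^X)=0,\qquad
\lim_{R\to\infty}\delta_K(\PP_R^X,\QQ_{\rho'})=0.
\]
\end{enumerate}
\end{proposition}

The three theorems are deduced in Section \ref{sec:main}.

\section{Proof of Proposition \ref{prop:neg}}\label{sec:neg}

We use induction on the number $n$ of nodes $x_0,\dots,x_{n-1}$, and it suffices to treat the pair $(0,1)$. The claim is obvious if $N\le1$ or $N\ge n-1$. So let $2\le N\le n-2$, and assume the proposition for all gases with fewer than $n$ nodes. By continuity it also holds for those gases when some weights vanish.

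Conditioning on one $\eta_j$ gives a finite log-gas with $n-1$ nodes. A real M\"obius map $\psi$ satisfies $|\psi(x)-\psi(y)|=|x-y|\,|\psi'(x)\psi'(y)|^{1/2}$, so applying it to the nodes only changes the weights. In particular we may allow a node at $\infty$, whose distances are omitted from $\Delta(S)$.

\subsection{A differential equation}

Put $s_j=2\eta_j-1$ and $\gamma=\beta/4$. For fixed nodes, the laws \eqref{eq:finite} are exactly those proportional to
\[
e^{h_0s_0}Z_s,\qquad Z_s=\prod_{i<j}|x_i-x_j|^{\gamma s_is_j}\exp\Big(\sum_{j\ge1}h_js_j\Big),
\]
with real $h_j$, on the set of $s$ with $\sum s_j=2N-n$. Let $A$ and $B$ be the sums of $Z_s$ over such $s$ with $s_0=-1$ and $s_0=1$, respectively. Define
\begin{equation}\label{eq:u}
u=\partial_{h_1}\log(A/B)=\E[s_1\mid s_0=-1]-\E[s_1\mid s_0=1].
\end{equation}
This is a bounded smooth function of the nodes and of $h_1,\dots,h_{n-1}$. We have to show that $u\ge0$.

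Write $y=x_0$ and $a_j=1/(y-x_j)$, and set
\[
D=\sum_{j\ge1}a_j\partial_{h_j},\qquad T=-\sum_{j\ge1}a_j\partial_{x_j},\qquad
\mathcal L=\partial_y^2+\gamma\big(\tfrac12-\gamma\big)D^2+T.
\]
The coefficient of $D^2$ is non-negative precisely when $\beta\le2$. For $\beta=2$, $\mathcal L$ is a multiple of the generator of $\mathrm{SLE}_4$, and \eqref{eq:LZ} below is the familiar equation for free field partition functions, see \cite{Du}.

\begin{lemma}\label{lem:pde}
With $v=\log(A/B)$ we have
\begin{equation}\label{eq:pde}
\mathcal Lu-\tfrac12(Dv)\,\partial_yu-\tfrac12(\partial_yv)\,Du=0.
\end{equation}
\end{lemma}

\begin{proof}
All sums run over indices $\ge1$. Let $m=\sum a_js_j$. Then $DZ_s=mZ_s$, $D^2Z_s=m^2Z_s$ and $\partial_yZ_s=\gamma s_0mZ_s$. Moreover,
\begin{align*}
\partial_y^2Z_s/Z_s&=\gamma^2m^2-\gamma s_0\sum a_j^2s_j,\\
TZ_s/Z_s&=\gamma s_0\sum a_j^2s_j-\gamma\sum_{i<j}a_ia_js_is_j
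=\gamma s_0\sum a_j^2s_j-\frac\gamma2\Big(m^2-\sum a_j^2\Big),
\end{align*}
where we used $(a_i-a_j)/(x_i-x_j)=a_ia_j$. Therefore
\begin{equation}\label{eq:LZ}
\mathcal LZ_s=\frac\gamma2\Big(\sum a_j^2\Big)Z_s,
\end{equation}
and $A$ and $B$ satisfy the same equation. We also have $\partial_yA=-\gamma DA$ and $\partial_yB=\gamma DB$. Hence, for $F=A$ and for $F=B$,
\[
\mathcal L\log F=\frac\gamma2\sum a_j^2-\frac\gamma2(D\log F)^2.
\]
Since $D\log A+D\log B=-\gamma^{-1}\partial_yv$, subtraction gives $\mathcal Lv=\frac12(Dv)(\partial_yv)$. Now apply $\partial_{h_1}$, which commutes with $\partial_y$, $D$ and $T$.
\end{proof}

\subsection{Colliding nodes}

\begin{lemma}\label{lem:collide}
Consider a sequence of finite log-gases, with arbitrary weights, whose $n$ nodes lie in $[0,1]$ and converge. Suppose that for some $x_*$ the set $C=\{j: x_j\to x_*\}$ satisfies $2\le|C|\le n-2$. Then $\limsup\Cov(\eta_0,\eta_1)\le0$.
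\end{lemma}

\begin{proof}
We may assume that the laws $\pi$ converge. Let $\varepsilon\to0$ be the diameter of $\{x_j:j\in C\}$. We first show that in the limit $\nu=|S\cap C|$ takes at most two values, which are consecutive.

For a set $U$ of indices put $p_U(t)=\prod_{j\in U}(t-x_j)$. Suppose that $|U|\ge|U'|+2$, and that the nodes of $U\cup U'$ lie in an interval of length $d\le1$ with left endpoint $b$. The polynomial $p=(t-b)^{|U|-|U'|-1}p_{U'}$ is monic of degree $|U|-1$, so Lagrange interpolation gives $\sum_{j\in U}p(x_j)/p_U'(x_j)=1$. Hence some $j\in U\setminus U'$ satisfies
\begin{equation}\label{eq:exchange}
\frac{\Delta(U\setminus j)\,\Delta(U'\cup j)}{\Delta(U)\,\Delta(U')}=\Big|\frac{p_{U'}(x_j)}{p_U'(x_j)}\Big|\ge\frac1{nd}.
\end{equation}
Let $S,S'$ be $N$-element sets with $|S\cap C|\ge|S'\cap C|+2$. Use \eqref{eq:exchange} with $d=\varepsilon$ to move an index in $C$ from $S$ to $S'$, and with $d=1$ to move an index outside $C$ from $S'$ to $S$. The weights cancel in $\pi(S)\pi(S')$, and the distances between $C$ and its complement are bounded below. So the exchange multiplies $\pi(S)\pi(S')$ by at least a constant times $\varepsilon^{-\beta}$. It follows that $\pi(S)\pi(S')\to0$. Thus $\nu\in\{r,r+1\}$ with probability tending to one, for some $r$.

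Consequently $\pi$ is asymptotic in total variation to the law
\[
\tilde\pi(S)\propto\Delta(S\cap C)^\beta\,\Delta(S\setminus C)^\beta\prod_{j\in S}z_j\prod_{j\in S\setminus C}|x_j-x_*|^{\beta\nu},\qquad \nu\in\{r,r+1\}.
\]
Under $\tilde\pi$ we have three facts.
\begin{itemize}
\item The set $S\cap C$, together with a node at $\infty$ that is occupied when $\nu=r$, is a finite log-gas with $|C|+1<n$ nodes.
\item The set $S\setminus C$, together with a node at $x_*$ that is occupied when $\nu=r+1$, is a finite log-gas with $n-|C|+1<n$ nodes.
\item The sets $S\cap C$ and $S\setminus C$ are independent given $\nu$.
\end{itemize}
If $\nu$ is constant, the extra nodes are simply omitted.

If $0$ and $1$ are both in $C$, or both outside $C$, the induction hypothesis gives $\Cov_{\tilde\pi}(\eta_0,\eta_1)\le0$. Applied to the extra nodes, it also shows that $\E_{\tilde\pi}[\eta_j\mid\nu]$ is non-decreasing in $\nu$ for $j\in C$ and non-increasing for $j\notin C$. By conditional independence this settles the remaining case.
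\end{proof}

\subsection{Proof of Proposition \ref{prop:neg}}

\begin{proof}
Suppose that $\inf u<0$, and take a minimizing sequence. Choose $h_0$ so that $\eta_0=1$ has probability $1/2$. Then $\Cov(\eta_0,\eta_1)=-u/8$, which has a positive limit. By a M\"obius map we send the smallest, second smallest and largest nodes to $0$, $1/2$ and $1$. We may assume that the nodes converge, and that all ratios $z_i/z_j$ converge in $[0,\infty]$.

A set of nodes with a common limit omits two of the three fixed nodes. So Lemma \ref{lem:collide} shows that the limits of the nodes are distinct.

Suppose that some ratio of weights is unbounded. Then there is a proper non-empty set $G$ of indices with $z_i/z_j\to\infty$ for $i\in G$, $j\notin G$. With probability tending to one we have $G\subset S$ if $|G|\le N$, and $S\subset G$ otherwise. So some $\eta_j$ is asymptotically constant. Conditioning on it and using the induction hypothesis, we get $\limsup\Cov(\eta_0,\eta_1)\le0$, a contradiction.

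Hence the infimum of $u$ is attained. The operator in \eqref{eq:pde} is a sum of squares of smooth vector fields plus a smooth vector field. By Bony's maximum principle \cite[Section 3]{Bony}, the set where $u$ is minimal is invariant under the flows of the squared fields, one of which is $\partial_y$. So $u$ keeps its negative value while $y$ moves towards a neighboring node, with the other variables of $u$ fixed. Choosing $h_0$ as before, we contradict Lemma \ref{lem:collide} with $|C|=2$.
\end{proof}

\section{Proof of Proposition \ref{prop:comp}}\label{sec:comp}

\subsection{A lemma}

\begin{lemma}\label{lem:dom}
Suppose that $\PP(w,N)$ is defined.
\begin{enumerate}
\item[(a)] For real $p$ we have $\PP(w|t-p|^\beta,N-1)\preceq\PP(w,N)$. Also $\PP(w,N-1)\preceq\PP(w,N)$.
\item[(b)] If $w_1\ge w$, $w_1=w$ on $K$, and $\PP(w_1,N)$ is defined, then $\delta_K(\PP(w_1,N),\PP(w,N))=0$.
\item[(c)] If $X(K)$ has mean $M$ under $\PP(w,N)$, then $\Var X(K)\le M$ and $\E(1+\varepsilon)^{X(K)}\le e^{\varepsilon M}$ for $\varepsilon>0$.
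\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a finite log-gas, and recall an argument of Feder and Mihail \cite{FM}. If $F$ is an increasing function of $S\setminus i$, then
\begin{equation}\label{eq:FM}
\E[F\mid\eta_i=1]\le\E[F\mid\eta_i=0].
\end{equation}
This is trivial for $N=1$ and $N=n-1$, and otherwise we use induction on $n$. Since $\sum_j\eta_j$ is constant, some $j\ne i$ has $\Cov(F,\eta_j\mid\eta_i=1)\ge0$. Put $F_{ab}=\E[F\mid\eta_i=a,\eta_j=b]$ and $\pi_a=\E[\eta_j\mid\eta_i=a]$. Then $F_{11}\ge F_{10}$. Proposition \ref{prop:neg} gives $\pi_1\le\pi_0$, and the induction hypothesis gives $F_{1b}\le F_{0b}$. Thus
\[
\pi_1F_{11}+(1-\pi_1)F_{10}\le\pi_0F_{11}+(1-\pi_0)F_{10}\le\pi_0F_{01}+(1-\pi_0)F_{00},
\]
which is \eqref{eq:FM}.

For a finitely supported measure, the first claim in (a) is \eqref{eq:FM} for an added node at $p$; by continuity $p$ may coincide with an existing node. Raising $z_i$ raises the probability that $\eta_i=1$ and does not change the conditional laws given $\eta_i$. So (b) follows from \eqref{eq:FM} by raising the weights outside $K$ one at a time.

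In general, choose Borel maps $\psi_l:\R\to\R$ of finite range that preserve $K$ and its complement, with $\psi_l(t)\to t$ and $|\psi_l(t)|\le|t|+C$. Replace $t_i$ by $\psi_l(t_i)$ in the factors $|t_i-t_j|$ and $|t_i-p|$. The resulting laws converge in total variation, by dominated convergence, and their images under $\psi_l$ are finite log-gases. Inclusion is a closed relation, so the couplings pass to the limit. The second claim in (a) follows from the first by letting $p\to\infty$.

For (c), note that the reduced Palm measure of $\PP(w,N)$ at $p$ is $\PP(w|t-p|^\beta,N-1)$. By (a) and induction, the $r$th factorial moment of $X(K)$ is at most $M^r$. Both bounds follow.
\end{proof}

By (c) and Chebyshev's inequality, \emph{if $X(K)$ is tight along a sequence of such ensembles, then its mean is bounded}.

\subsection{Proof of Proposition \ref{prop:comp}}

\begin{proof}
Let $w=w_2|q|^\beta$. Lemma \ref{lem:dom} (a) gives $\PP(w,N_1)\preceq\PP_2$. Let $\tilde w$ equal $w_1$ on $K$ and $w$ elsewhere. By part (b) of the lemma, $\delta_K(\PP_1,\PP(\tilde w,N_1))=0$. The density of $\PP(\tilde w,N_1)$ with respect to $\PP(w,N_1)$ is proportional to a function between $1$ and $(1+\varepsilon)^{X(K)}$. By part (c), these two laws are at total variation distance at most $e^{\varepsilon M}-1$. The triangle inequality completes the proof.
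\end{proof}

\section{Proof of Proposition \ref{prop:sand}}\label{sec:sand}

Put
\[
E_{\rho,m}(t)=\prod_{j>m}\Big(1-\frac{\rho^2t^2}{j^2}\Big).
\]
This is $E_R^X$ for $X=\Z/\rho$ and $R=m/\rho$. It has exponential type $\pi\rho$ and is $O(|t|^{-2m-1})$ on $\R$. Fix an integer $k\ge\kappa/\beta$. For $\rho<\rho_*$ and $m>k$ let
\[
\QQ_{\rho,m}=\PP\big(|E_{\rho,m}|^\beta,\,2m-k\big).
\]
The particles of this ensemble live on the whole line. It is defined: integrability follows from the choice of $k$, and for $\sigma>\rho$ infinitely many sets $I_n$ miss $\Z/\rho$. Since $E_{\rho,m}/E_{\rho,m+1}$ is a quadratic with real zeros, Lemma \ref{lem:dom} (a) gives
\begin{equation}\label{eq:mono}
\QQ_{\rho,m}\preceq\QQ_{\rho,m+1}.
\end{equation}

\subsection{Three lemmas}

We write $\|f\|=(\int|f|^\beta\varphi\,d\mu)^{1/\beta}$ and $\sinc t=\sin(\pi t)/(\pi t)$.

\begin{lemma}\label{lem:sample}
Let $\rho<\rho_*$. There are $C$ and $\ell$ such that every entire function $f$ of exponential type at most $\pi\rho$ satisfies
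\[
|f(z)|\le C(1+|z|)^\ell e^{\pi\rho|\Im z|}\,\|f\|.
\]
\end{lemma}

\begin{proof}
Take $\sigma>\rho$ in Assumption \ref{ass}. There are points $t_n\in I_n$ with $|f(t_n)|^\beta\varphi(t_n)\le\|f\|^\beta/\mu(I_n)$. Hence $|f(t_n)|\le C(1+|t_n|)^\ell\|f\|$ for a fixed integer $\ell$.

We use a theorem of Duffin and Schaeffer \cite{DS}. If $|t_n-n/\sigma|\le L$ and $|t_n-t_{n'}|\ge c$ for $n\ne n'$, then every entire $g$ of type at most $\tau<\pi\sigma$ satisfies $\sup_\R|g|\le C\sup_n|g(t_n)|$, with $C$ depending only on $\tau,\sigma,L,c$.

For real $x$, apply this to $g(z)=f(z)\sinc^\ell(b(z-x))$, where $0<b\ell<\sigma-\rho$. We obtain $|f(x)|\le C(1+|x|)^\ell\|f\|$. The Phragm\'en--Lindel\"of theorem, applied to $f(z)(z\pm i)^{-\ell}$ in the two half-planes, gives the claim.
\end{proof}

For an admissible $X$ let $\xi_X(t)=\prod_{p\in X}(1-t/p)$, with the factor $t$ for $p=0$.

\begin{lemma}\label{lem:move}
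Let $X$ have law $\QQ_{\rho,m}$ and $\xi(t)=E_{\rho,m}(t)\prod_{x\in X}(t-x)$, or let the law of $X$ be a Gibbs state and $\xi=\xi_X$. Put
\[
f_x(t)=\frac{\xi(t)}{\xi'(x)(t-x)}\quad(x\in X),\qquad \Phi(X)=\sum_{x\in X}\varphi(x).
\]
Then
\begin{align}
\E\sum_{x\in X\cap K}\frac{\|f_x\|^\beta}{1+\Phi(X)}&\le\mu(K),\label{eq:out}\\
\E\sum_{x\in X}\frac{\varphi(x)}{1+X(K)}\int_K|f_x|^\beta d\mu&\le\int\varphi\,d\mu.\label{eq:in}
\end{align}
\end{lemma}

\begin{proof}
Moving a particle from $x$ to $y$ multiplies the density by $|f_x(y)|^\beta$. So for measurable $G\ge0$,
\[
\E\sum_{x\in X}\int G(X\setminus x,x,y)\,|f_x(y)|^\beta d\mu(y)\le\E\sum_{y\in X}\int G(X\setminus y,x,y)\,d\mu(x).
\]
For a Gibbs state we first restrict $x,y$ to $[-R,R]$, and then let $R\to\infty$. Now take
\[
G(Y,x,y)=\frac{\chi_K(x)\varphi(y)}{1+\Phi(Y)}\qquad\text{and}\qquad G(Y,x,y)=\frac{\varphi(x)\chi_K(y)}{1+Y(K)}.
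\]
For the first choice use $1+\Phi(X\setminus y)\ge\Phi(X)$. For the second use $1+(X\setminus y)(K)=X(K)$ when $y\in X\cap K$.
\end{proof}

The third lemma will allow us to insert the walls at $\pm R$.

\begin{lemma}\label{lem:wall}
Fix $\rho<\rho_*$, $a>1$ and $b\in(0,1)$. There is $c>0$ such that the following holds for large $m$. Let $q\not\equiv0$ be a polynomial with only real zeros, and let $N+\deg q\le2(1-b)m$. Then $\PP(|E_{\rho,m}q|^\beta,N)\preceq\QQ_{\rho,m}$, and with probability at least $1-e^{-cm}$ all $N$ particles lie in $[-am/\rho,am/\rho]$.
\end{lemma}

\begin{proof}
The domination follows from Lemma \ref{lem:dom} (a). Let $d=\lfloor bm\rfloor$. Given the other particles, one particle has law proportional to $|f|^\beta d\mu$, where $f/E_{\rho,m}$ is a polynomial of degree at most $2m-2d$. Lagrange interpolation at the points $j/\rho$, $|j|\le m$, gives
\[
t^{2d}f(t)=\sum_{|j|\le m}(j/\rho)^{2d}f(j/\rho)\sinc(\rho t-j).
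\]
By Lemma \ref{lem:sample},
\[
|f(t)|\le Cm^{\ell+1}\Big(\frac{m}{\rho|t|}\Big)^{2d}\Big(\int|f|^\beta d\mu\Big)^{1/\beta}.
\]
Since $\mu$ has polynomial growth, the particle satisfies $|t|>am/\rho$ with a probability that is exponentially small in $m$. Sum over the $N\le2m$ particles.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sand} (a)}

\begin{proof}
By \eqref{eq:mono} there are increasing random sets $X_m$, $m>k$, with laws $\QQ_{\rho,m}$. Let $X$ be their union and $\QQ_\rho$ its law. Let $x_0=\min X_{k+1}$, and let $f_m$ be the function $f_{x_0}$ of Lemma \ref{lem:move} for $X_m$. Thus $f_m(x_0)=1$.

On the event $x_0\in K$, Jensen's formula and Lemma \ref{lem:sample} give
\[
X_m([x_0-r,x_0+r])\le C_K(1+r)+\log^+\|f_m\|.
\]
Hence $\Phi(X_m)\le C_K(1+\log^+\|f_m\|)$, and \eqref{eq:out} yields
\[
\sup_m\ \E\Big[\chi_K(x_0)\,\frac{\|f_m\|^\beta}{1+\log^+\|f_m\|}\Big]<\infty.
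\]
So $\|f_m\|$ is tight, and by Fatou's lemma it is almost surely bounded along a subsequence.

By Lemma \ref{lem:sample}, a further subsequence of $f_m$ converges locally uniformly. The limit $f$ is real on $\R$, has type at most $\pi\rho$, grows at most polynomially on $\R$, and satisfies $f(x_0)=1$. By Hurwitz's theorem $X$ is locally finite, and $X\setminus x_0$ is the zero set of $f$. In particular $X_m\cap K=X\cap K$ for large $m$. The mean of $X(K)$ is finite by the remark after Lemma \ref{lem:dom}.

The function $f$ is in the Cartwright class. By the Cartwright--Levinson theorem \cite[Lecture 17]{Lev2}, $X$ is admissible with some density $\tilde\rho\in[0,\rho]$, and $(t-x_0)f(t)$ is a constant multiple of $\xi_X(t)$. Lemma \ref{lem:wall} with $q=1$ shows that $X([-am/\rho,am/\rho])\ge\lfloor2(1-b)m\rfloor$ with probability tending to one. Thus $\tilde\rho\ge\rho(1-b)/a$ almost surely, and so $\tilde\rho=\rho$.

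We have seen that $f$ does not depend on the subsequence along which $\|f_m\|$ is bounded. By tightness, $f_m\to f$ locally uniformly in probability. Given the rest of $X_m$, the particles of $X_m$ in $[-R,R]$ form an ensemble on that interval with weight
\[
\Big|(t-x_0)f_m(t)\prod_{x\in X_m\cap[-R,R]}(t-x)^{-1}\Big|^\beta.
\]
This weight converges uniformly, in probability, to a positive multiple of $|E_R^X|^\beta$. The conditional laws therefore converge to $\PP_R^X$ in total variation, in probability. Testing against bounded functions of the configuration in a bounded set, we conclude that $\QQ_\rho$ is a Gibbs state.
\end{proof}

\subsection{Estimates for the weights}

The estimates in this subsection are a variant of \cite[Proposition 1.5]{KM}. Let
\[
V(s)=(1+s)\log(1+s)+(1-s)\log(1-s),\qquad s\in[-1,1].
\]
This function is even and continuous, it increases on $[0,1]$, and $V(0)=V'(0)=0$. For $X$ admissible with density $\rho$, write
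\begin{equation}\label{eq:g}
\log E_R^X(t)=-\varepsilon_Rt+g_R(t)\quad(|t|\le R),\qquad \varepsilon_R=\sum_{|p|>R}\frac1p\to0.
\end{equation}
Then $g_R(0)=g_R'(0)=0$. Uniformly for $s$ in compact subsets of $(-1,1)$,
\[
Rg_R''(Rs)=-\frac1R\sum_{|p|>R}\frac1{(p/R-s)^2}\ \longrightarrow\ -\rho\int_{|x|>1}\frac{dx}{(x-s)^2}=-\rho V''(s).
\]
Integrating twice, we get for each fixed $a<1$
\begin{equation}\label{eq:g1}
g_R(t)=-(\rho+o(1))\,R\,V(t/R),\qquad|t|\le aR,
\end{equation}
where $o(1)$ is uniform in $t$. The function $g_R$ is concave with its maximum at $0$, and $V$ is continuous at $\pm1$. So we also have
\begin{equation}\label{eq:g2}
g_R(t)\le-(\rho-o(1))\,R\,V(t/R),\qquad|t|\le R.
\end{equation}

These estimates apply to $E_{\rho,m}$, for which $\varepsilon_R=0$. For $x=\rho|t|\ge m$ we have
\[
|E_{\rho,m}(t)|=E_{\rho,m}(m/\rho)\,|\sinc(x-m)|\prod_{j=-m}^{m-1}\frac{m-j}{x-j}\le E_{\rho,m}(m/\rho).
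\]
Consequently
\begin{align}
\log E_{\rho,m}(t)&=-(1+o(1))\,m\,V(\rho t/m),&&|t|\le am/\rho,\label{eq:l1}\\
\log|E_{\rho,m}(t)|&\le-(1-o(1))\,m\,V\big(\min(\rho|t|/m,1)\big),&&t\in\R.\label{eq:l2}
\end{align}

The linear term in \eqref{eq:g} will be absorbed by the polynomials
\[
q_\pm(t)=\Big(1\pm\frac{\varepsilon_Rt}{d}\Big)^d,\qquad d=\lfloor|\varepsilon_R|R\rfloor+1=o(R).
\]
They have only real zeros, and $0\le q_\pm(t)\le e^{\pm\varepsilon_Rt}$ on $[-R,R]$. The functions $q_\pm$, $E_R^X$ and $E_{\rho,m}$ all tend to $1$ uniformly on $K$ as $R,m\to\infty$.

\subsection{Proof of Proposition \ref{prop:sand} (b)}

\begin{proof}
\emph{The upper bound.} Choose $\lambda\in(\rho,\rho')$ and $a\in(\lambda/\rho',1)$. Put
\[
m=\lfloor\lambda R\rfloor,\qquad J=[-aR,aR],\qquad F=E_{\rho',m}\,q_-.
\]
Since $m\le\rho'R$, the estimates \eqref{eq:l2} and \eqref{eq:g1} give, for large $R$ and $t\in J$,
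\[
\log|E_{\rho',m}(t)|\le-(\lambda-o(1))\,R\,V(t/R)\le g_R(t).
\]
Thus $|F|\le E_R^X$ on $J$.

We have $N(R)+d=(2\rho+o(1))R$, so Lemma \ref{lem:wall} applies. It shows that $\PP(|F|^\beta,N(R))\preceq\QQ_{\rho'}$, and that all particles of this ensemble lie in $J$ with probability tending to one. In particular $\PP_R^X$ is defined. Conditioning on this event gives the ensemble $\tilde\PP=\PP(|F|^\beta\chi_J,N(R))$. Hence $\delta_K(\tilde\PP,\QQ_{\rho'})\to0$, and $X(K)$ has bounded mean under $\tilde\PP$.

Proposition \ref{prop:comp} with $q=1$ now gives $\delta_K(\PP_R^X,\tilde\PP)\to0$. Therefore $\delta_K(\PP_R^X,\QQ_{\rho'})\to0$. By the remark after Lemma \ref{lem:dom}, the mean number of particles in $K$ under $\PP_R^X$ stays bounded.

\emph{The lower bound.} Fix $n>k$ and $0<\rho_1<\lambda<\rho$, and put $m=\lceil\lambda R\rceil$. By \eqref{eq:l1} and \eqref{eq:g2}, for large $R$ and $|t|\le R$,
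\[
\log E_{\rho_1,m}(t)\ge-(\lambda+o(1))\,R\,V(t/R)\ge g_R(t).
\]
Let $q=q_+E_{\rho_1,n}/E_{\rho_1,m}$. This polynomial has only real zeros, and $|q|E_R^X\le|E_{\rho_1,n}|$ on $[-R,R]$. The two sides differ on $K$ by a factor that tends uniformly to $1$. For large $R$,
\[
\deg q\le d+2(m-n)\le N(R)-(2n-k).
\]
Proposition \ref{prop:comp} gives $\delta_K(\QQ_{\rho_1,n},\PP_R^X)\to0$.

As $\rho_1\uparrow\rho$, the ensemble $\QQ_{\rho_1,n}$ tends to $\QQ_{\rho,n}$ in total variation, by dominated convergence. As $n\to\infty$, the latter tends to $\QQ_\rho$ in total variation on $K$. Hence $\delta_K(\QQ_\rho,\PP_R^X)\to0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:univ}, \ref{thm:order} and \ref{thm:stat}}\label{sec:main}

A Gibbs state $\PP$ agrees on $[-R,R]$ with $\int\PP_R^X\,d\PP(X)$. So Proposition \ref{prop:sand} and dominated convergence show that every Gibbs state $\PP$ of density $\rho$ satisfies
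\begin{equation}\label{eq:between}
\QQ_\rho\preceq\PP\preceq\QQ_{\rho'},\qquad\rho<\rho'<\rho_*.
\end{equation}

\subsection{Proof of Theorem \ref{thm:univ}}

\begin{proof}
For $l\in\mathbb N$, let $M_l(\rho)$ be the mean of $X([-l,l])$ under $\QQ_\rho$. It is finite, and by \eqref{eq:between} it is non-decreasing in $\rho$. Let $\mathcal E$ be the countable set of points at which some $M_l$ is not right-continuous.

Let $K=[-l,l]$ and $\rho\notin\mathcal E$. The inclusion coupling gives $\delta_K(\QQ_{\rho'},\QQ_\rho)\le M_l(\rho')-M_l(\rho)$. Letting $\rho'\downarrow\rho$ in Proposition \ref{prop:sand} (b), we see that $\delta_K(\QQ_\rho,\PP_R^X)$ and $\delta_K(\PP_R^X,\QQ_\rho)$ both tend to zero.

Let $B$ be any event that depends on the configuration in $K$, and let $A_j$ be the event that $K$ contains more than $j$ particles. The part of $B$ with exactly $j$ particles in $K$ is disjoint from $A_j$. Its union with $A_j$ is increasing, and so is $A_j$. Its probability therefore converges, uniformly in $B$. Summing over $j$ gives convergence in total variation on $K$. Averaging over $X$ gives the uniqueness of the Gibbs state.
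\end{proof}

\subsection{Proof of Theorem \ref{thm:order}}

\begin{proof}
We first note that $\QQ_\rho$ is pure. Otherwise, conditioning on a non-trivial event in $\mathcal T$ and on its complement gives two different Gibbs states of density $\rho$. Both dominate $\QQ_\rho$ by \eqref{eq:between}, and $\QQ_\rho$ is a convex combination of them. So both agree with $\QQ_\rho$ on increasing events, which is a contradiction.

States of different densities are ordered by \eqref{eq:between}. It remains to fix $\rho$ and consider a pure Gibbs state $\PP$ of that density. Choose a coupling $X_0\subset X$ of $\QQ_\rho$ and $\PP$, and let $Y=X\setminus X_0$.

\emph{Step 1: $|Y|$ is bounded by a constant independent of $\PP$.} Write $\xi=\xi_X$ and $\xi_0=\xi_{X_0}$, so that $\xi=\xi_0\xi_Y$. The product of an admissible configuration with density $\rho\ge0$ has exponential type $\pi\rho$, see \cite[Chapter II]{Lev1}. Thus $\xi$ has type $\pi\rho$ and $\xi_Y$ has type zero. By \eqref{eq:out} and Lemma \ref{lem:sample}, almost surely
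\begin{equation}\label{eq:up}
|\xi(t+i)|\le C(1+|t|)^{\ell+1},\qquad t\in\R.
\end{equation}
In this step the constants $C,c>0$ are random.

Some set $I_n$ misses $X_0$, so $\int_K|\xi_0|^\beta d\mu>0$ for large $K$. The series in \eqref{eq:in} converges almost surely, and its terms are therefore bounded. Hence
\begin{equation}\label{eq:low}
|\xi_0'(x)|\ge c(1+|x|)^{-1-\kappa/\beta},\qquad x\in X_0.
\end{equation}
Let $x<x'$ be consecutive points of $X_0$, and let $h(z)=\xi_0(z)/((z-x)(z-x'))$. The function $h$ is a limit of polynomials with real zeros outside $[x,x']$. So $|h(t+i)|\ge|h(t)|$, and $\log|h|$ is concave on $[x,x']$. For $t$ in this interval,
\[
|\xi_0(t+i)|\ge\frac{x'-x}{2}\,\min\big(|h(x)|,|h(x')|\big)=\frac12\min\big(|\xi_0'(x)|,|\xi_0'(x')|\big).
\]
Since $X_0$ has positive density, $|x|,|x'|\le C(1+|t|)$. Together with \eqref{eq:up} and \eqref{eq:low}, this gives
\[
|\xi_Y(t+i)|\le C(1+|t|)^{j_*},\qquad j_*=\ell+2+\kappa/\beta.
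\]
An entire function of exponential type zero with such a bound on a line is a polynomial of degree at most $j_*$. Thus $|Y|\le j_*$.

\emph{Step 2: the number of extra particles determines $\PP$.} Choose $j\le j_*$ such that the event $H=\{|Y|=j\}$ has positive probability. For a bounded function $G$ of the configuration in $K$, put
\[
G_R^{(j)}(X_0)=\int G\;d\PP\big(|E_R^{X_0}|^\beta\chi_{[-R,R]},\ X_0([-R,R])+j\big).
\]
We give it the value $0$ if the ensemble is not defined, which almost surely does not happen for large $R$.

On $H\cap\{Y\subset[-R,R]\}$ we have $G_R^{(j)}(X_0)=\E_\PP[G\mid\mathcal T_R](X)$. Since $\PP$ is pure, backward martingale convergence gives
\[
\E\big[\,|G_R^{(j)}(X_0)-\E_\PP G|\,\chi_H\big]\to0.
\]
The first factor is measurable with respect to the $\sigma$-field $\mathcal T_R$ of $X_0$. Since $\QQ_\rho$ is pure, the conditional probability of $H$ given this $\sigma$-field converges in $L^1$ to a positive constant. So the factor $\chi_H$ can be dropped, and
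\begin{equation}\label{eq:index}
\E_\PP G=\lim_{R\to\infty}\E_{\QQ_\rho}G_R^{(j)}.
\end{equation}

The right-hand side of \eqref{eq:index} depends on $\PP$ only through $j$. Hence there are at most $j_*+1$ pure states of density $\rho$. If $G$ is increasing, then by Lemma \ref{lem:dom} (a) the quantity $G_R^{(j)}$ is non-decreasing in $j$ as long as the ensembles are defined. So these states are totally ordered.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stat}}

\begin{proof}
The periodic case is, after rescaling, a special case of the random one.

A translate of an admissible configuration $X$ is admissible, and its product is a constant multiple of the translate of $\xi_X$. The Gibbs property for the intervals $[-R,R]$ implies the same property for every bounded interval $I$, with weight $|\xi_X(t)/\prod_{x\in X\cap I}(t-x)|^\beta$. So translation carries the Gibbs states for $\mu$ to those for the translated medium. By \eqref{eq:between}, $\QQ_\rho$ is the smallest Gibbs state of density $\rho$, and it is therefore translated along with $\mu$. It depends measurably on $\mu$ by construction.

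Averaging $\QQ_\rho$ over $\mu$ gives a process that is invariant under integer translations and has density $\rho$ almost surely. By the ergodic theorem it has on average $\rho$ points in $[0,1)$. Hence
\[
\E\big[M_l(\rho')-M_l(\rho)\big]\le(2l+1)(\rho'-\rho),\qquad\rho<\rho'<\rho_0.
\]
Letting $\rho'\downarrow\rho$, we find that almost surely every $M_l$ is right-continuous at $\rho$.
\end{proof}

\appendix
\section{Two examples}\label{app}

\subsection{An exceptional density}

Let $\beta=2$ and
\[
\mu=\sum_{n\in\Z}\delta_n+\frac{dt}{4\pi(1+t^2)}.
\]
Then $\rho_*=\infty$. The configurations $X=\Z$ and $X'=\Z\cup\{1/2\}$ are admissible with density $1$. For $R\ge1$, the measures $\PP_R^X$ and $\PP_R^{X'}$ are orthogonal polynomial ensembles. Their intensities with respect to $\mu$ are
\[
\sup_f\frac{|f(t)|^2}{\int_{[-R,R]}|f|^2d\mu},
\]
where $f/E_R^X$ runs over the polynomials of degree less than the number of particles.

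For $X$ these functions are $f=\sum_{|j|\le R}f(j)\sinc(t-j)$, so the intensity is at most $1$. For $X'$ we may take $f=\sin\pi t$, so the intensity is at least $4\sin^2\pi t$, which is at least $2$ on $K=[1/4,3/4]$.

If $1\notin\mathcal E$, both laws would converge to $\QQ_1$. By Lemma \ref{lem:dom} (c), the mean numbers of particles in $K$ would then have the same limit. Hence $1\in\mathcal E$.

\subsection{Failure of Proposition \ref{prop:neg} for $\beta>2$}

Take two particles on four nodes $x_1<x_2<x_3<x_4$, and write $d_{ij}=|x_i-x_j|$. Negative correlation of $\eta_1$ and $\eta_3$ means that
\[
(d_{13}d_{24})^\beta z_2z_4\le(d_{12}^\beta z_2+d_{14}^\beta z_4)(d_{23}^\beta z_2+d_{34}^\beta z_4).
\]
Put $A=d_{12}d_{34}$ and $B=d_{14}d_{23}$, so that $d_{13}d_{24}=A+B$. The inequality holds for all weights if and only if $(A+B)^{\beta/2}\le A^{\beta/2}+B^{\beta/2}$, that is, if and only if $\beta\le2$.

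\end{document}
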